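\documentclass[a4paper]{article}
\usepackage{theorem,amsmath,amssymb}
\usepackage[small]{titlesec}

\theoremstyle{change} \allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\SSp}{\mathrm{Sp}}
\newcommand{\OF}{\mathfrak{o}}
\newcommand{\AI}{\mathcal{AI}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\mat}[4]{\left[\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right]}
\newcommand{\qed}{\hspace*{\fill}\rule{1ex}{1ex}}

\newtheorem{theorem}{Theorem.}[subsection]
\newtheorem{lemma}[theorem]{Lemma.}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
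{\Large Non-vanishing of $L$-functions for $\GSp_4\times\GL_2$\\[0.5ex] in Anticyclotomic Towers}

\vspace{3ex}
\begin{minipage}{75ex}
{\sc Abstract.} Fix a generic, cuspidal, automorphic representation $\pi$ of ${\rm PGSp}_4$ over $\Q$, an imaginary quadratic field $K$, and any prime $p$. We prove that the degree-$8$ central value $L(\frac12,\pi\times\AI(\Lambda))$ is non-zero for infinitely many anticyclotomic characters $\Lambda$ of $K$ of prescribed infinity type whose conductor is a power of $p$, up to a bounded factor at the ramified primes of $\pi$. The exponents of $p$ that occur have bounded gaps. The infinity type is subject to one explicit condition, which is empty for Maa{\ss} forms. For Siegel eigenforms twisted by CM forms of large weight we deduce that a positive proportion of the values in each tower are non-zero.
\end{minipage}
\end{center}

\section{Introduction}
Let $\A$ be the ring of adeles of $\Q$, let $\pi=\otimes\pi_v$ be an irreducible, cuspidal, automorphic representation of $\GSp_4(\A)$ with trivial central character, and let $K$ be an imaginary quadratic field. A character $\Lambda$ of $K^\times\A^\times\backslash\A_K^\times$ is called \emph{anticyclotomic}. It induces an automorphic representation $\AI(\Lambda)$ of $\GL_2(\A)$, and our subject is the central value of the degree eight $L$-function $L(s,\pi\times\AI(\Lambda))$. There are two reasons to ask whether this value is zero. The integral representation for $\GSp_4\times\GL_2$ due to Furusawa \cite{Fu}, which Pitale and Schmidt \cite{PS} extended to ramified twists, requires a non-zero Bessel period of $\pi$ for some pair $(K,\Lambda)$, and Furusawa and Morimoto \cite{FM} have shown that this period is governed by $L(\frac12,\pi\times\AI(\Lambda))$. Moreover, the values at characters of $p$-power conductor are those interpolated by anticyclotomic $p$-adic $L$-functions, such as the one of Hsieh and Yamana \cite{HY}.

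In lower degree, non-vanishing along such a tower of characters is a theorem of Rohrlich \cite{Ro} for Hecke $L$-functions, and of Vatsal \cite{Va} and Cornut and Vatsal \cite{CV} for $\GL_2$. For $\GSp_4$ there are about $p^n$ characters of conductor $p^n$, while the $L$-functions have conductor about $p^{8n}$. Such a family is far too short for the known methods of computing moments.

The available results in this degree let either the field or the ramification vary freely. Saha \cite{Sa} proved that a Siegel cusp form of full level has non-zero Fourier coefficients at infinitely many fundamental discriminants. This gives unramified characters $\Lambda$, but the field $K$ cannot be chosen in advance. Jiang and Zhang \cite{JZ} found a non-vanishing twist for generic representations of unitary groups in at most four variables, without control over its ramification. Radziwi{\l}{\l} and Yang \cite{RY} treated Dirichlet twists on $\GL_4$ by averaging over many moduli. To our knowledge, no result has been available for $\GSp_4$ with both $K$ and $p$ given.

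In this paper we prove such a result. We say that $\Lambda$ has \emph{weight} $w$ if $\Lambda_\infty(z)=(z/\bar z)^w$. Its \emph{conductor} is the least positive integer $f$ such that $\Lambda$ is trivial on the units of $\widehat\Z+f\widehat\OF_K$. Thus the characters of weight $0$ are the ring class characters. For $w>0$ the representation $\AI(\Lambda)$ belongs to a holomorphic CM form of weight $2w+1$. Let $\{\pm\nu_1,\pm\nu_2\}$ be the infinitesimal character of $\pi_\infty$, written in the four-dimensional representation of the dual group. We call an integer $w\geq0$ \emph{admissible} if
\begin{equation}\label{admeq}
 \pm\nu_1,\ \pm\nu_2\ \notin\ w+\tfrac12+\Z_{\geq0}.
\end{equation}
If neither $\nu_i$ lies in $\frac12+\Z$, then every $w$ is admissible. The following is proved in Theorem \ref{globalthm}.

\vspace{1ex}
{\bf Theorem 1.} \emph{Assume that $\pi$ is globally generic. There is a positive integer $c$, divisible only by primes at which $\pi$ is ramified, with the following property. Let $K$ be any imaginary quadratic field, $p$ any prime, and $w$ any admissible weight. Then there is a constant $C$ such that, among any $C$ consecutive non-negative integers, there is an $n$ for which
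$$
 L(\tfrac12,\pi\times\AI(\Lambda))\neq0
$$
for some anticyclotomic character $\Lambda$ of weight $w$ and conductor $c'p^n$, where $c'\mid c$ and $p\nmid c'$.}

\vspace{1ex}
The prime $p$ may be split, inert or ramified in $K$, and $\pi_p$ is arbitrary. We do not assume that $\pi$ is ordinary, tempered or cohomological. If $\pi$ has full level, then $c=1$. For Siegel modular forms we obtain the following in Theorem \ref{siegelthm}.

\vspace{1ex}
{\bf Theorem 2.} \emph{Let $\Phi$ be a cuspidal Siegel eigenform of weight $k$ for $\SSp_4(\Z)$ which is not a Saito-Kurokawa lift, and let $K$ and $p$ be arbitrary. Suppose that $w\geq k-1$, or that $w=0$ and $\Phi$ has a non-zero Fourier coefficient whose discriminant is that of $K$. Then the conclusion of Theorem 1 holds for $\pi_\Phi$, with $c=1$. If in addition $w\neq k-1$, then $L(\frac12,\pi_\Phi\times\AI(\Lambda))\neq0$ for a positive proportion of the characters $\Lambda$ of weight $w$ and $p$-power conductor.}

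\vspace{1ex}
For $0<w<k-1$ the root number is $-1$ and all the central values vanish. Hence, in positive weight, the root number is the only obstruction to non-vanishing in the tower. For Maa{\ss} forms we get the following in Theorem \ref{maassthm}.

\vspace{1ex}
{\bf Theorem 3.} \emph{Let $f$ and $g$ be non-proportional Hecke-Maa{\ss} cusp forms for $\SL_2(\Z)$, and let $K$ and $p$ be arbitrary. Then each of
$$
 L(\tfrac12,{\rm Sym}^3f\times\AI(\Lambda))\qquad\text{and}\qquad
 L(\tfrac12,f\times\AI(\Lambda))\,L(\tfrac12,g\times\AI(\Lambda))
$$
is non-zero for infinitely many ring class characters $\Lambda$ of $p$-power conductor.}

\vspace{1ex}
These results fall short of what one expects in two respects. We do not obtain all but finitely many characters, and we cannot prescribe their restriction to the torsion subgroup of the Galois group of the tower. Also, for $w=0$ the hypothesis in Theorem 2, which is Assumption 1 of \cite{PS}, should be unnecessary. That case is proved by a separate and easier argument.

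Let us describe the proof of Theorem 1. A suitable sum of Bessel periods of conductor about $p^r$ is a single Fourier coefficient of a cusp form in $\pi$, and therefore of a function on the Jacobi group. We expand this function spectrally, which gives an identity reminiscent of Motohashi's formula \cite{Mo}. The discrete spectrum contributes an almost periodic function of $r$. The continuous spectrum contributes $A(r\log p)$, up to a phase, where $A$ is the Fourier transform of an integrable function. Since $\pi$ is generic, $A$ is not zero. If the periods vanish on long intervals of $r$, then both contributions vanish there separately. This only gives zeros of $A$ in a lattice. However, the vanishing persists when we translate by a prime of $K$ above a split prime $q$. The translation brings in cusp forms of level $q$, about which we know nothing, but no new Eisenstein series. It follows that $A(r\log p-\log q)$ is small. These points approximate every real number, which is a contradiction.

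The use of Fourier-Jacobi coefficients to study Fourier coefficients follows \cite{Sa}. The integral of a Fourier-Jacobi coefficient against an Eisenstein series is a special case of those in \cite{GRS1}. Our computation at $q$ is a local form of the relations for the operator $V_q$ in \cite{EZ} and \cite{KS}, and the same Euler factor occurs in the work of Paul, Pitale, Saha and Schmidt \cite{PPSS}.

Sect.\ \ref{setupsec} fixes notation. Sects.\ \ref{nonarchsec} and \ref{archsec} contain the non-archimedean and the archimedean calculations. We combine them in Sect.\ \ref{globalsec} to prove Theorem 1, and we turn to modular forms in Sect.\ \ref{modsec}.

\section{General setup}\label{setupsec}
Let $\psi$ be the character of $\Q\backslash\A$ with $\psi_\infty(x)=e^{2\pi ix}$. It is unramified at all finite places, and we use the same letter for its local components. In this section $F$ is a completion of $\Q$. All representations are smooth, and we often write $g\phi$ for $\pi(g)\phi$.

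\subsection{The Jacobi group}
Let $G=\GSp_4$ be defined by the form $\mat{}{1_2}{-1_2}{}$. Put
$$
 u(x,y,z)=\begin{bmatrix}1_2&X\\&1_2\end{bmatrix}\ \text{ with }X=\begin{bmatrix}x&y\\y&z\end{bmatrix},\qquad
 m(A,\lambda)=\begin{bmatrix}A\\&\lambda\,{}^t\!A^{-1}\end{bmatrix},
$$
and $m(A)=m(A,1)$. Let $U$ be the group of all $u(x,y,z)$, and let
$$
 h(t)=m(\mat{t}{}{}{1}),\qquad n(v)=m(\mat{1}{}{v}{1}),\qquad n'(v)=m(\mat{1}{v}{}{1}).
$$
We will constantly use the relations
\begin{equation}\label{releq}
\begin{aligned}
 n(v)u(x,y,z)n(v)^{-1}&=u(x,y+vx,z+2vy+v^2x),& h(t)^{-1}n(v)h(t)&=n(tv),\\
 h(t)u(x,y,z)h(t)^{-1}&=u(t^2x,ty,z),& h(t)n'(v)h(t)^{-1}&=n'(tv).
\end{aligned}
\end{equation}
We let $\SL_2\subset G$ act on the first and third coordinates, and write $s_2$ for the image of $\mat{}{1}{-1}{}$. The elements $n(v)u(0,y,z)$ form a Heisenberg group $\mathcal H$, and $J=\SL_2\ltimes\mathcal H$ is the \emph{Jacobi group}. Its center consists of the $u(0,0,z)$. With $B=\{h(t)\}U$ we have
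\begin{equation}\label{bruhateq}
 J(F)=B(F)s_2U(F)\ \sqcup\ \bigsqcup_{v\in F}B(F)n(v),
\end{equation}
and likewise over $\Q$. The elements $u(x,y,0)n'(v)$ form the unipotent radical $N$ of a Klingen parabolic subgroup of $G$. The $h(t)$ are central in its Levi factor.

\subsection{The Bessel subgroup}
Let $-D$ be the discriminant of $K$. As in \cite{Fu} and \cite{PS}, write $D=4a-b^2$ with $b\in\{0,1\}$ and put $S=\mat{a}{b/2}{b/2}{1}$. We need two characters of $U$,
$$
 \theta(u(x,y,z))=\psi(ax+by+z),\qquad\theta_0(u(x,y,z))=\psi(z).
$$
A \emph{$\theta$-functional} on a representation is a linear form which transforms under $U$ by $\theta$. If $F=\R$ we require it to be continuous.

We identify $\OF_K$ with $\Z+\Z\xi_0$, where $\xi_0=\mat{0}{1}{-a}{-b}$. This makes $K^\times$ the group of rational points of a torus $T$, which we embed in $G$ by $g\mapsto m(g,\det g)$. The character $\theta$ is fixed by $T$ and by the element
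$$
 \sigma=n(-b)h(-1)\in J(\Z).
$$

\subsection{Induced representations of $J(F)$}\label{indsec}
For a character $\chi$ of $F^\times$, let $I(\chi)$ be the induced representation of $J(F)$ on functions satisfying
$$
 f(uh(t)g)=\theta_0(u)\chi(t)|t|^{3/2}f(g),\qquad u\in U(F),\ t\in F^\times.
$$
Its Hermitian dual is $I(\bar\chi^{-1})$. Tensoring with the Schr\"odinger-Weil representation $\omega$ identifies genuine representations of the metaplectic cover of $\SL_2(F)$ with representations of $J(F)$ having central character $\psi$. It takes the principal series to the $I(\chi)$, and for non-archimedean $F$ it takes the Jacquet module to the space $V_{U,\theta_0}$ of twisted coinvariants. See \cite[Chapters 2, 3, 5]{BS}. The following facts are therefore translations of standard ones for the metaplectic group \cite{Wa}.
\begin{description}
 \item[(J1)] Let $F$ be non-archimedean. Then $I(\chi)$ is irreducible unless $\chi^2=|\cdot|^{\pm1}$. The space $I(\chi)_{U,\theta_0}$ has dimension two, and the characters of $h(F^\times)$ occurring in it are $\chi^{\pm1}|\cdot|^{3/2}$.
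 \item[(J2)] Let $F$ be non-archimedean. The dimension of the space of vectors fixed by a given compact-open subgroup is bounded over all irreducible representations with central character $\psi$. (This is uniform admissibility \cite{Be1}, whose proof applies to finite central covers.)
 \item[(J3)] If $F=\R$ and $\chi$ is unitary, then $I(\chi)$ is the space of smooth vectors in an irreducible unitary representation.
\end{description}
Let $\pi$ be a generic, irreducible representation of $G(F)$, realized on functions with $W(u(x,y,z)n'(v)g)=\psi(z+v)W(g)$. If $|\chi|=|\cdot|^s$ with $s$ sufficiently negative, then
\begin{equation}\label{localZeq}
 Z_\chi(W)(g)=\int_{F^\times}W(h(t)g)\chi(t)^{-1}|t|^{-3/2}\,d^\times t,\qquad g\in J(F),
\end{equation}
converges and defines a $J(F)$-map $\pi\to I(\chi)$. This map is not zero. Indeed, integrating $n'(v)W$ against a Schwartz function of $v$ multiplies $W(h(t))$ by the Fourier transform of that function.

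\section{Local non-archimedean theory}\label{nonarchsec}
Three kinds of primes will occur: the prime $p$ of the tower, an auxiliary split prime $q$, and all others.

\subsection{Spherical vectors}
Let $F=\Q_\ell$ and $J_0=J(\Z_\ell)$. Put $\delta=\diag(\ell,\ell,1,1)$ and $J_1=\delta J_0\delta^{-1}$, which is again a subgroup of $J(F)$.

\begin{lemma}\label{sphlemma}
\begin{enumerate}
 \item Let $i\in\{0,1\}$. If $\chi$ is ramified, then $I(\chi)^{J_i}=0$. Otherwise $I(\chi)^{J_i}$ is spanned by the function $f_i$ supported on $B(F)J_i$ with $f_i(1)=1$.
 \item Every generic, irreducible representation of $G(F)$ contains a $J_0$-fixed Whittaker function $W$ for which $t\mapsto W(h(t))$ is not zero.
\end{enumerate}
\end{lemma}
{\bf Proof.} i) By the Iwasawa decomposition of $\SL_2(F)$, every double coset in $B(F)\backslash J(F)/J_i$ contains some $n(v)$. If $f$ is fixed by $J_i$, then (\ref{releq}) gives $f(n(v))=\psi(v^2x)f(n(v))$ for $x\in\ell^i\Z_\ell$. Hence $f(n(v))=0$ unless $v\in\Z_\ell$, in which case $n(v)\in J_i$. The inducing character is trivial on $B(F)\cap J_i$ exactly when $\chi$ is unramified.

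ii) Take $\chi=|\cdot|^s$ with $s$ sufficiently negative. By (J1), the map $Z_\chi$ is onto. Average a preimage of $f_0$ over $J_0$.\qed

\subsection{The operator $\UU$}\label{Usec}
Let $F=\Q_p$. Fix a character $\mu$ of $\Z_p^\times$ with $\mu^2\neq1$, of conductor $p^f$. Let $J_\mu=\Gamma_0(p^f)\ltimes\mathcal H(\Z_p)$, and view $\mu$ as a character of $J_\mu$ through the upper left entry of the $\SL_2$-component. For a representation $V$ of $J(F)$, let $V^\mu$ be the subspace on which $J_\mu$ acts by $\mu$. For $\phi\in V^\mu$ put
$$
 \UU\phi=p^{3/2}\int_{U(\Z_p)}u\,h(p)\phi\,du.
$$
We have $J_\mu=U(\Z_p)h(\Z_p^\times)J_\mu^-$, where $J_\mu^-$ is generated by $n(\Z_p)$ and the lower unipotent matrices in $\Gamma_0(p^f)$. Since $h(p)^{-1}J_\mu^-h(p)\subset J_\mu^-$, the operator $\UU$ preserves $V^\mu$. Every $\theta$-functional $\mathcal W$ satisfies
\begin{equation}\label{shifteq}
 \mathcal W(\UU^r\phi)=p^{3r/2}\,\mathcal W(h(p^r)\phi),\qquad r\geq0.
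\end{equation}
If $\chi|_{\Z_p^\times}=\mu^{-1}$, let $f_\mu\in I(\chi)^\mu$ be the function supported on $B(F)s_2J_\mu=B(F)s_2U(\Z_p)$ with $f_\mu(s_2)=1$. From (\ref{releq}) and $s_2h(p)=h(p)^{-1}s_2$ we get
\begin{equation}\label{fmueq}
 \UU f_\mu=\chi(p)^{-1}f_\mu.
\end{equation}

\begin{lemma}\label{Ulemma}
There is an integer $M$, depending only on $\mu$, such that the following holds for every irreducible, unitarizable representation $V$ of $J(F)$ with central character $\psi$. The space $\UU^MV^\mu$ has dimension at most one, and $\UU$ acts on it by a scalar of absolute value $1$. If $V=I(\chi)$, then this space is zero unless $\chi|_{\Z_p^\times}=\mu^{\pm1}$, and it is spanned by $f_\mu$ if $\chi|_{\Z_p^\times}=\mu^{-1}$.
\end{lemma}
{\bf Proof.} By (J2) we can choose $M\geq\dim V^\mu$ for all $V$. Then $\UU$ is invertible on $\UU^MV^\mu$. Now $\UU^r\phi$ is $p^{3r/2}h(p^r)$ applied to the average of $\phi$ over $h(p^r)^{-1}U(\Z_p)h(p^r)$. This average is zero for large $r$ if $\phi$ maps to zero in $V_{U,\theta_0}$. Hence $\UU^MV^\mu$ injects into the $\mu$-eigenspace of $h(\Z_p^\times)$ in $V_{U,\theta_0}$, where $\UU$ becomes $p^{3/2}h(p)$.

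Suppose this eigenspace is not zero. By Frobenius reciprocity $V$ embeds in some $I(\chi')$ with $\chi'|_{\Z_p^\times}=\mu$. Since $\mu^2\neq1$, it follows from (J1) that $V=I(\chi')$, that the eigenspace is a line, and that $\UU$ acts on it by $\chi'(p)$. As $V$ is unitarizable, $I(\chi')\cong I(\bar\chi'^{-1})$, so $\bar\chi'^{-1}$ equals $\chi'$ or $\chi'^{-1}$. The second case would make $\mu$ real. Thus $\chi'$ is unitary. The last assertion follows from (J1) and (\ref{fmueq}).\qed

\subsection{Conductors}
We keep $F=\Q_p$. The next lemma says that translation by $h(p^r)$ detects only characters of conductor about $p^r$.

\begin{lemma}\label{condlemma}
Let $\pi$ be a representation of $G(F)$, and let $\phi\in\pi$ have image zero in the Jacquet module $\pi_N$. There is a constant $C_0$ with the following property. Let $\Lambda$ be a character of $T(F)/F^\times$ of conductor $p^n$, and let $\mathcal B$ be a $\theta$-functional on $\pi$ which transforms under $T(F)$ by $\Lambda$. Then
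$$
 \mathcal B(h(p^r)\phi)=0\qquad\text{whenever }r\geq C_0\text{ and }|r-n|\geq C_0.
$$
\end{lemma}
{\bf Proof.} Let $\phi$ be fixed by the principal congruence subgroup $\Gamma$ of level $p^e$, with $e\geq1$. Put $t(y)=1+y\xi_0$. For $i\geq1$, the units of $\Z_p+p^i\Z_p\xi_0$ are generated by $\Z_p^\times$ and the $t(y)$ with $y\in p^i\Z_p$. We have
\begin{equation}\label{conjeq}
 h(p^r)^{-1}t(p^rv)h(p^r)=m(g,\det g),\qquad g=\begin{bmatrix}1&v\\-ap^{2r}v&1-bp^rv\end{bmatrix}.
\end{equation}
If $n>r+e$, choose $v\in p^e\Z_p$ with $\Lambda(t(p^rv))\neq1$. The element (\ref{conjeq}) lies in $\Gamma$, and so $\mathcal B(h(p^r)\phi)=0$.

For the other range, choose $j\geq0$ such that $\phi$ has average zero over the group $N_j$ of all $u(x,y,0)n'(v)$ with $y,v\in p^{-j}\Z_p$ and $x\in p^{-2j}\Z_p$. Let $r>n+j$, and let $r$ be so large that (\ref{conjeq}) lies in $n'(v)\Gamma$ for all $v\in p^{-j}\Z_p$. The latter condition does not involve $\Lambda$. For these $v$ we have $\Lambda(t(p^rv))=1$, so that
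$$
 \mathcal B(h(p^r)n'(v)\phi)=\mathcal B(h(p^r)\phi).
$$
Moreover, $\theta$ is trivial on $h(p^r)(N_j\cap U)h(p^r)^{-1}$. Hence $\mathcal B(h(p^r)g\phi)$ is independent of $g\in N_j$, and averaging shows that it is zero.\qed

\subsection{Main local theorem}
Let $F=\Q_q$, where $q$ splits in $K$, and fix $v\in\Z$ with $a+bv+v^2\equiv0\pmod q$. Let $\pi$ be an unramified, irreducible representation of $G(F)$ with trivial central character and spherical vector $\phi^\circ$. Let $\lambda_q$ be the sum of its four Satake parameters.

The lattice $\mat{1}{}{v}{q}\Z_q^2$ is stable under $\xi_0$. Since $\Z_q^2$ is free of rank one over the principal ideal ring $\OF_K\otimes\Z_q$, this lattice equals $t_q\Z_q^2$ for some $t_q\in T(F)$. With $\delta=\diag(q,q,1,1)$ we obtain
\begin{equation}\label{tqeq}
 t_q\phi^\circ=n(v)h(q^{-1})\delta\phi^\circ.
\end{equation}

\begin{theorem}\label{localthm}
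Let $\chi$ be unitary, let $Y$ be a vector space with trivial action, and let $Z:\pi\to I(\chi)\otimes Y$ be a $J(F)$-map. If $\chi$ is ramified, then $Z(t_q\phi^\circ)=0$. If $\chi$ is unramified, then every $\theta$-functional $\mathcal W$ on $I(\chi)\otimes Y$ satisfies
$$
 \mathcal W\big(Z(t_q\phi^\circ)\big)=\frac{\lambda_q\,q^{-1/2}}{|1+\chi(q)q^{-1/2}|^2}\;\mathcal W\big(Z(\phi^\circ)\big).
$$
\end{theorem}
{\bf Proof.} The vector $\delta\phi^\circ$ is fixed by $J_1$. So Lemma \ref{sphlemma} and (\ref{tqeq}) give the first assertion. For unramified $\chi$ the same lemma gives $Z(\phi^\circ)=f_0\otimes y_0$ and $Z(\delta\phi^\circ)=f_1\otimes y_1$ with $y_0,y_1\in Y$. The Hecke operator of $\delta$ yields
\begin{align*}
 q^{3/2}\lambda_q\phi^\circ={}&\sum_{x,y,z}u(x,y,z)\delta\phi^\circ+\sum_{v',z}u(0,0,z)n(v')h(q^{-1})\delta\phi^\circ\\
 &+\sum_xu(x,0,0)\,\diag(q,1,1,q)\phi^\circ+\diag(1,1,q,q)\phi^\circ,
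\end{align*}
where all variables run modulo $q$. The vectors in the second line are fixed by $u(0,0,q^{-1})$, so $Z$ kills them. We apply $Z$ and evaluate at $1$. The number $f_1(n(v')h(q^{-1}))$ equals $\chi(q)^{-1}q^{3/2}f_1(n(v'/q))$, which is zero unless $q\mid v'$. Therefore
\begin{equation}\label{y1eq}
 q^{3/2}\lambda_q\,y_0=q^3\big(1+\chi(q)^{-1}q^{-1/2}\big)\,y_1.
\end{equation}
Next, the elements $1$ and $u(qx,0,0)h(q)s_2$, with $x$ modulo $q$, represent $J_1/(J_0\cap J_1)$. Summing the translates of $f_0$ gives a multiple of $f_1$, which we find by evaluating at $1$:
\begin{equation}\label{Veq}
 f_0+\sum_xu(qx,0,0)h(q)f_0=\big(1+\chi(q)q^{-1/2}\big)f_1.
\end{equation}
Put $\mathcal W_0(f)=\mathcal W(f\otimes y_0)$, and apply $\mathcal W_0\circ n(v)h(q^{-1})$ to (\ref{Veq}). The vector $n(v)h(q^{-1})f_0$ is fixed by $u(0,q^{-1},2vq^{-1})$. The value of $\theta$ at this element is not $1$, because $(b+2v)^2\equiv-D\not\equiv0\pmod q$. So the first term contributes zero. Each of the other $q$ terms contributes
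$$
 \mathcal W_0\big(n(v)u(x/q,0,0)f_0\big)=\psi\big((a+bv+v^2)x/q\big)\mathcal W_0(f_0)=\mathcal W_0(f_0).
$$
Hence $\mathcal W_0(n(v)h(q^{-1})f_1)=q(1+\chi(q)q^{-1/2})^{-1}\mathcal W_0(f_0)$. Together with (\ref{tqeq}) and (\ref{y1eq}), this gives the formula.\qed

\section{Local archimedean theory}\label{archsec}
Here $F=\R$. We show that a $\theta$-functional which factors through $I(\chi)$ cannot, in general, vanish on all vectors of an admissible weight.

\subsection{The Casimir element}
Let $X_+,H,X_-$ be the standard basis of $\mathfrak{sl}_2$. Let $P,Q,R$ be the derivatives at zero of $n(v)$, $u(0,y,0)$ and $u(0,0,z)$, respectively. Then $R$ is central in the Lie algebra of $J$, and $[P,Q]=2R$. After inverting $R$, put
$$
 X_+'=X_+-\frac{Q^2}{4R},\qquad X_-'=X_-+\frac{P^2}{4R},\qquad
 H'=H-\frac{PQ}{2R}+\frac12=H-\frac{QP}{2R}-\frac12.
$$
These elements commute with $P$ and $Q$ and satisfy the relations of $\mathfrak{sl}_2$. Hence
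$$
 \Omega=(H'-1)^2+4X_+'X_-'=(H'+1)^2+4X_-'X_+'
$$
is central, and $R^2\Omega$ lies in the enveloping algebra. On $I(\chi)$ and on $\theta$-functionals $R$ acts by $2\pi i$, so $\Omega$ acts on both.

Suppose that $\chi(t)=t^s$ for $t>0$. Every $f\in I(\chi)$ satisfies $(X_+f)(1)=(Qf)(1)=0$ and $(Hf)(1)=(s+\frac32)f(1)$. The first formula for $\Omega$ now shows that
\begin{equation}\label{caseq}
 \Omega\text{ acts on }I(\chi)\text{ by }s^2.
\end{equation}

\subsection{The local archimedean theorem}
Let $\pi$ be an irreducible Casselman-Wallach representation of $G(\R)$ with trivial central character. A vector has \emph{weight} $w$ if $T(\R)=\C^\times$ acts on it by $(z/\bar z)^w$.

\begin{theorem}\label{archthm}
Let $w\geq0$ satisfy (\ref{admeq}). There are a sign $\varepsilon$ and a finite set $\Sigma\subset\C$ with the following property. If $\mathcal B$ is a non-zero $\theta$-functional on $\pi$ with $\mathcal B\circ\sigma=\varepsilon\mathcal B$ and $\mathcal B\circ\Omega=\lambda\mathcal B$, where $\lambda\notin\Sigma$, then $\mathcal B$ is non-zero on some vector of weight $w$.
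\end{theorem}
{\bf Proof.} Conjugating by an element $n(v)h(t)$ of $J(\R)$, we may assume that $S=1_2$ and $\sigma=h(-1)$. Then $T(\R)$ is generated by $m(\SO(2))$ and the center.

By Casselman's theorem, $\pi$ is a quotient of a principal series representation, and we pull $\mathcal B$ back to it. We view the latter as induced from the opposite Siegel parabolic subgroup and restrict sections to the open cell. This gives functions $f$ of $X=\mat{x}{y}{y}{z}$ with values in a principal series representation $\tau$ of $\GL_2(\R)$. On them $\SSp_4(\R)$ acts by
\begin{equation}\label{modeleq}
 \Big(\begin{bmatrix}A_1&A_2\\A_3&A_4\end{bmatrix}f\Big)(X)=\tau(A_1+XA_3)\,f\big((A_1+XA_3)^{-1}(A_2+XA_4)\big).
\end{equation}
Let $e_{ij}$ be the action in $\tau$ of the elementary matrices in $\mathfrak{gl}_2$. Put $H_0=e_{11}-e_{22}$, $Y_0=e_{12}+e_{21}$, $\kappa=e_{12}-e_{21}$ and $E_\pm=\frac12(H_0\pm iY_0)$. With a suitable choice of the order and signs of $\nu_1,\nu_2$ we have $e_{11}+e_{22}=-2\nu_1-3$, and the standard basis $(\xi_n)_{n\in\Z}$ of the $\SO(2)$-finite vectors of $\tau$ satisfies
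$$
 \kappa\xi_n=2in\,\xi_n,\qquad E_\pm\xi_n=(\nu_2+\tfrac12\pm n)\xi_{n\pm1},\qquad \tau(\mat{-1}{}{}{1})\xi_n=\varepsilon\xi_{-n}.
$$
The last relation defines $\varepsilon$.

On sections with compact support in the open cell, $\mathcal B$ has the form
$$
 \mathcal B(f)=\beta\Big(\int f(X)e^{-2\pi i(x+z)}\,dX\Big)
$$
for a continuous functional $\beta$ on $\tau$. Moreover, $\beta$ determines $\mathcal B$; see \cite{GW}. (This is Bruhat theory, as in \cite{KV}. A flag outside the open cell is fixed by a group of transvections in $U(\R)$, and $\theta$ is non-trivial on that group because $S$ is definite.) Put $\beta_n=\beta(\xi_n)$. The relation $\mathcal B\circ\sigma=\varepsilon\mathcal B$ gives $\beta_{-n}=\beta_n$.

Differentiating (\ref{modeleq}) gives $X_+=\partial_x$, $Q=\partial_y$, $R=\partial_z$ and
\begin{gather*}
 H=e_{11}-2x\partial_x-y\partial_y,\qquad P=e_{21}-x\partial_y-2y\partial_z,\\
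 X_-=xe_{11}+ye_{21}-x^2\partial_x-xy\partial_y-y^2\partial_z.
\end{gather*}
The operator $R^2\Omega$ commutes with translations, so it has constant coefficients. To find its symbol, apply the second formula for $\Omega$ to $e^{2\pi i(x+z)}\xi$ and evaluate at $X=0$. This function and its image under $H'$ are killed by $Q$, and the result is $\Omega_\tau\xi$, where
\begin{align*}
 \Omega_\tau&=(e_{11}+\tfrac32)^2+e_{21}^2\\
 &=\nu_1^2-\nu_1H_0+\tfrac14(H_0^2+Y_0^2+\kappa^2)-\tfrac14(Y_0\kappa+\kappa Y_0).
\end{align*}
Thus $\beta\circ\Omega_\tau=\lambda\beta$. Using $H_0^2+Y_0^2-\kappa^2=4\nu_2^2-1$, we obtain
\begin{equation}\label{receq}
 \lambda\beta_n=\big(\nu_1^2+\nu_2^2-\tfrac14-2n^2\big)\beta_n-\alpha_n\beta_{n+1}-\alpha_{-n}\beta_{n-1},
\end{equation}
where $\alpha_n=(n+\frac12+\nu_1)(n+\frac12+\nu_2)$. By (\ref{admeq}), $\alpha_n\neq0$ for $n\geq w$.

Let $\Sigma$ be the set of eigenvalues of the tridiagonal matrix in (\ref{receq}), truncated to $|n|<w$. It is empty if $w=0$. Suppose that $\mathcal B$ vanishes on all vectors of weight $w$. Taking for $f$ a rotation invariant function times $\xi_{\pm w}$, we get $\beta_w=\beta_{-w}=0$. Since $\lambda\notin\Sigma$, it follows that $\beta_n=0$ for $|n|<w$. Now (\ref{receq}) at $n=w$ gives $\beta_{w+1}=0$; for $w=0$ we use $\beta_{-1}=\beta_1$ here. By induction all $\beta_n$ vanish. Hence $\mathcal B=0$, a contradiction.\qed

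\section{Global theory}\label{globalsec}
From now on $\pi$ is an irreducible, cuspidal, automorphic representation of $G(\A)$ with trivial central character. From Sect.\ \ref{spectralsec} to the end of this section it is globally generic. We write $[U]=U(\Q)\backslash U(\A)$.

\subsection{Bessel periods}
For a function $\phi$ on $G(\Q)\backslash G(\A)$ or on $J(\Q)\backslash J(\A)$ put
$$
 \FF(\phi)=\int_{[U]}\phi(u)\theta(u)^{-1}\,du.
$$
For $\phi\in\pi$, the function $t\mapsto\FF(t\phi)$ lives on the compact group $K^\times\A^\times\backslash\A_K^\times$. Its Fourier coefficients are the \emph{Bessel periods} $\mathcal B_\Lambda(\phi)$, so that
\begin{equation}\label{besseleq}
 \FF(t\phi)=\sum_\Lambda\Lambda(t)\mathcal B_\Lambda(\phi),\qquad t\in T(\A).
\end{equation}
We use Theorem 1.1 (1) of \cite{FM}. It states that if $\mathcal B_\Lambda\neq0$ on $\pi$, and if at one finite place both $\pi_v$ and its theta lift to ${\rm GSO}_{4,2}$ are generic, then the partial $L$-function of $\pi\times\AI(\Lambda)$ is non-zero at $\frac12$, once enough places are omitted.

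Each $\pi$ we consider has a transfer $\Pi$ to $\GL_4(\A)$ which is an isobaric sum of unitary cuspidal representations with trivial central characters; see \cite{AS} for generic $\pi$ and \cite{PSS} for Siegel eigenforms. At an unramified prime that splits in $K$, the theta lift of $\pi_v$ is given by $\Pi_v$ (see \cite{GT}), and both are generic. The omitted Euler factors are finite and non-zero at $\frac12$. Hence
\begin{equation}\label{FMeq}
 \mathcal B_\Lambda\neq0\text{ on }\pi\quad\Longrightarrow\quad L(\tfrac12,\pi\times\AI(\Lambda))\neq0.
\end{equation}

\subsection{Fourier-Jacobi coefficients and Eisenstein series}\label{spectralsec}
Let $\mathcal L$ be the subspace of $L^2(J(\Q)\backslash J(\A))$ with central character $\psi$. For $\phi\in\pi$, the Fourier-Jacobi coefficient
$$
 \phi^J(g)=\int_{\Q\backslash\A}\phi(u(0,0,z)g)\psi(-z)\,dz,\qquad g\in J(\A),
$$
is a smooth, rapidly decreasing vector in $\mathcal L$, and $\FF(\phi)=\FF(\phi^J)$.

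Multiplication by theta series identifies $\mathcal L$ with the tensor product of $\omega$ and the genuine $L^2$-space of the metaplectic cover of $\SL_2(\A)$; see \cite[Sect.\ 7.3]{BS}. For an idele class character $\chi$, call $f\in I(\chi)$ \emph{standard} if it is a finite sum of tensors of a Schwartz function with a flat section that is finite under the maximal compact subgroup. Standard vectors are dense. Their Eisenstein series
$$
 E(f)(g)=\sum_{\gamma\in B(\Q)\backslash J(\Q)}f(\gamma g)
$$
are sums of products of theta series and metaplectic Eisenstein series, so they continue meromorphically in $\chi$. By the spectral decomposition \cite{MW},
$$
 \mathcal L\cong\widehat\bigoplus_i\,\mathcal L_i\ \oplus\int^\oplus I(\chi)\,d\chi.
$$
Here the $\mathcal L_i$ are irreducible, and $\chi$ runs over the unitary idele class characters modulo $\chi\sim\chi^{-1}$, with a multiple of Lebesgue measure on each component.

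The map $\phi\mapsto\phi^J$ has nuclear source, so it disintegrates along this decomposition \cite[\S1]{Be2}. The functional $\FF$ is continuous on smooth vectors by Sobolev's lemma, so it disintegrates as well \cite{Pe}. We obtain
\begin{equation}\label{spectraleq}
 \FF(\phi)=\sum_i\FF(\phi^J_i)+\int\FF_\chi(Z_\chi\phi)\,d\chi,
\end{equation}
where $\phi_i^J$ is the projection to $\mathcal L_i$, and the sum and the integral converge absolutely. For almost all $\chi$, the map $Z_\chi:\pi\to I(\chi)$ is continuous and $J(\A)$-equivariant, and $\FF_\chi$ is a $\theta$-functional invariant under $\sigma\in J(\Q)$. Testing against wave packets shows that, for standard $f$,
\begin{equation}\label{identifyeq}
 \langle Z_\chi\phi,f\rangle=\langle\phi^J,E(f)\rangle,\qquad\FF_\chi(f)=\FF(E(f)).
\end{equation}

Both right hand sides unfold when $E(f)$ converges. For the first, expand $\int_{[U]}\phi(un'(v)g)\theta_0(u)^{-1}du$ in a Fourier series in $v$. The constant term contains an integration over $N(\Q)\backslash N(\A)$, so it is zero. Hence
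$$
 \int_{[U]}\phi(ug)\theta_0(u)^{-1}\,du=\sum_{t\in\Q^\times}W_\phi(h(t)g),
$$
where $W_\phi$ is the Whittaker function of $\phi$. Suppose that $W_\phi=\prod W_v$ and $|\chi|=|\cdot|^s$ with $s$ sufficiently negative. Then, with the local maps (\ref{localZeq}) and suitable measures,
\begin{equation}\label{unfold1eq}
 \langle\phi^J,E(f)\rangle=\big\langle\otimes_vZ_{\chi_v}(W_v),f\big\rangle,\qquad f\in I(\bar\chi^{-1}).
\end{equation}
For the second we use (\ref{bruhateq}). The cosets $Bn(v)$ contribute nothing, since $S$ is non-singular. So, for $f=\otimes f_v\in I(\chi)$ and $s$ sufficiently large,
\begin{equation}\label{unfold2eq}
 \FF(E(f))=\prod_v\int_{\Q_v^2}f_v(s_2u(x,y,0))\psi(-ax-by)\,dx\,dy.
\end{equation}

\subsection{The choice of the cusp form}
If $\pi_\ell$ is unramified, let $W_\ell$ be the spherical Whittaker function with $W_\ell(1)=1$. If $\pi_\ell$ is ramified, choose $W_\ell$ as in Lemma \ref{sphlemma} ii). It is fixed by the principal congruence subgroup of some level $\ell^{e_\ell}$. Let $c$ be the product of these $\ell^{e_\ell}$. It depends only on $\pi$.

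Now fix $K$, $p$ and an admissible $w$, and let $\varepsilon$ be the sign from Theorem \ref{archthm}. The Jacquet module $(\pi_p)_N$ has finite length, so only finitely many characters of $h(\Z_p^\times)$ occur in it. Choose a character $\mu$ of $\Z_p^\times$ which does not occur, with $\mu^2\neq1$ and $\mu(-1)=\varepsilon$. Then every vector of $\pi_p^\mu$ has image zero in $(\pi_p)_N$. Let $M$ be as in Lemma \ref{Ulemma}. Let $\chi_0$ be the idele class character of finite order which is unramified outside $p$ and equals $\mu^{-1}$ on $\Z_p^\times$. Put $\chi_t=\chi_0|\cdot|^{it}$ for $t\in\R$.

\begin{lemma}\label{choicelemma}
There is a vector $\phi=\otimes\phi_v\in\pi$, with $\phi_\infty$ of weight $w$, with $\phi_p\in\UU^M\pi_p^\mu$, and with $\phi_\ell=W_\ell$ for all primes $\ell\neq p$, such that the integrable function
$$
 e(t)=\FF_{\chi_t}(Z_{\chi_t}\phi)
$$
is non-zero on a set of positive measure.
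\end{lemma}
{\bf Proof.} First let $\chi=\chi_0|\cdot|^s$ with $s$ sufficiently negative. At the unramified primes $\ell\neq p$ we have $Z_{\chi_\ell}(W_\ell)(1)=1+O(\ell^{-2})$, with an implied constant as small as we like. At a ramified prime $\ell\neq p$ this value is a non-zero Laurent series in $\ell^s$, and we choose $s$ away from its zeros. The map $Z_{\chi_p}$ is onto by (J1), so $f_\mu$ has a preimage in $\pi_p^\mu$. Let $\phi_p$ be $\UU^M$ applied to this preimage. Then $Z_{\chi_p}(\phi_p)\neq0$ by (\ref{fmueq}). This fixes the finite part $\phi_{\rm fin}$ of $\phi$. Since $Z_{\chi_\infty}\neq0$, the pairing (\ref{unfold1eq}) is non-zero for some vector in $\pi_\infty\otimes\phi_{\rm fin}$ and some standard $f$. By meromorphic continuation and (\ref{identifyeq}), the map $Z_{\chi_t}$ is non-zero on $\pi_\infty\otimes\phi_{\rm fin}$ for almost all $t$.

Let $f_{\rm fin}$ be the tensor product of $f_\mu$ at $p$ and $f_0$ at all other primes. By Lemmas \ref{sphlemma} and \ref{Ulemma},
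$$
 Z_{\chi_t}(\phi_\infty\otimes\phi_{\rm fin})=Y_t(\phi_\infty)\otimes f_{\rm fin}
$$
for a continuous $J(\R)$-map $Y_t:\pi_\infty\to I(\chi_{t,\infty})$. For almost all $t$ this map is non-zero, and so it has dense image by (J3).

Next consider (\ref{unfold2eq}) for $f=f_\infty\otimes f_{\rm fin}$ and large $s$. The factor at $p$ is $1$. At a prime $\ell\neq p$ the integrand is $1$ on $\Z_\ell^2$. Elsewhere it vanishes unless $|x|>1$ and $|y|\leq|x|$, where its absolute value is $|x|^{-s-3/2}$. So the product over the finite places is non-zero. The archimedean factor is non-zero for a suitable $f_\infty$ supported in the open cell, and hence for a standard one. By meromorphic continuation, $\FF_{\chi_t}$ is non-zero on $I(\chi_{t,\infty})\otimes f_{\rm fin}$ for almost all $t$.

It follows that
$$
 \mathcal B_t(\phi_\infty)=\FF_{\chi_t}(Y_t(\phi_\infty)\otimes f_{\rm fin})
$$
is a non-zero $\theta$-functional on $\pi_\infty$ for almost all $t$. By (\ref{caseq}), $\mathcal B_t\circ\Omega=-t^2\mathcal B_t$. The finite part of $\sigma$ acts on $f_{\rm fin}$ by $\mu(-1)=\varepsilon$, and $\FF_{\chi_t}$ is invariant under $\sigma$, so $\mathcal B_t\circ\sigma=\varepsilon\mathcal B_t$. By Theorem \ref{archthm}, $\mathcal B_t$ is non-zero on the space of vectors of weight $w$ for almost all $t$. This space has a countable dense subset, and one of its elements serves as $\phi_\infty$.\qed

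\subsection{Main global theorem}
We need a supply of auxiliary primes.

\begin{lemma}\label{primelemma}
Let $\epsilon>0$. For all sufficiently large $x$, the interval $(x,(1+\epsilon)x]$ contains a prime $q$ which splits in $K$ and satisfies $\lambda_q\neq0$.
\end{lemma}
{\bf Proof.} Let $\eta$ be the quadratic character of $K$, and consider
$$
 L(s,\Pi\times\tilde\Pi)\,L(s,\Pi\times(\tilde\Pi\otimes\eta))
$$
with the ramified factors removed. This function has a pole at $s=1$. It has no zero on ${\rm Re}(s)=1$ by \cite{Sh}. It has no other pole on that line, because the cuspidal summands of $\Pi$ have trivial central characters. Its negative logarithmic derivative has the non-negative coefficients $(1+\eta(q)^j)|a(q^j)|^2\log q$, where $a(q^j)$ is the $j$-th power sum of the Satake parameters. By the Wiener-Ikehara theorem, their sum over $q^j\leq x$ is asymptotic to a positive multiple of $x$.

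The terms with $j\geq2$ contribute $o(x)$, since $\sum_{j\geq2}\sum_q|a(q^j)|^2q^{-j}\log q$ converges. For the large $j$ this follows from the bound towards the Ramanujan conjecture in \cite{RS}. For each fixed $j$ it is Hypothesis H of \cite{RS}, which is known for $\GL_n$ with $n\leq4$; see \cite{Ki}. Since $a(q)=\lambda_q$, the lemma follows.\qed

\begin{theorem}\label{globalthm}
Let $\pi$ be globally generic, let $c$ be as above, and let $K$, $p$ and an admissible $w$ be given. Let $\mathcal N$ be the set of $n\geq0$ for which there is a character $\Lambda$ of weight $w$ and conductor $c'p^n$, with $c'\mid c$ and $p\nmid c'$, such that $\mathcal B_\Lambda\neq0$ on $\pi$. Then $\mathcal N$ meets every sufficiently long interval of non-negative integers. For each such $\Lambda$ we have $L(\frac12,\pi\times\AI(\Lambda))\neq0$.
\end{theorem}
{\bf Proof.} The last assertion is (\ref{FMeq}). Suppose that $\mathcal N$ misses arbitrarily long intervals. Let $\phi$ be as in Lemma \ref{choicelemma}, and let $C_0$ be the constant of Lemma \ref{condlemma} for $\phi_p$. Let $\mathcal E$ be the set of integers $r\geq C_0$ at distance at least $C_0$ from $\mathcal N$. It contains arbitrarily long intervals.

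Let $h(p^r)$ act at the place $p$. If $\mathcal B_\Lambda(h(p^r)\phi)\neq0$, then $\Lambda$ has weight $w$, and the part of its conductor prime to $p$ divides $c$. By Lemma \ref{condlemma} there is no such $\Lambda$ when $r\in\mathcal E$. So (\ref{besseleq}) and (\ref{shifteq}) give
\begin{equation}\label{vanisheq}
 \FF(\UU^r\phi)=0\quad\text{and}\quad\FF(\UU^rt_q\phi)=0\qquad\text{for }r\in\mathcal E,
\end{equation}
for every split prime $q\neq p$ at which $\pi$ is unramified.

We apply (\ref{spectraleq}) to these two vectors. By Lemma \ref{Ulemma}, the operator $\UU$ acts on each discrete component by a scalar of absolute value $1$. By Lemmas \ref{sphlemma} and \ref{Ulemma} and Theorem \ref{localthm}, only the characters $\chi_t$ contribute to the continuous part. There $\UU$ acts by $\chi_{0,p}(p)^{-1}p^{it}$. After multiplying by $\chi_{0,p}(p)^r$ and a non-zero constant, each of the two quantities in (\ref{vanisheq}) takes the form
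\begin{equation}\label{twopartseq}
 \sum_ic_iX_i^r+\int_\R p^{irt}\rho(t)e(t)\,dt\qquad\text{for all }r\geq0,
\end{equation}
where $|X_i|=1$ and $\sum|c_i|<\infty$. For the first vector $\rho=1$. For the second, Theorem \ref{localthm} gives
$$
 \rho(t)=\frac{\lambda_q\,q^{-1/2}}{|1+\zeta_q\,q^{-1/2-it}|^2},\qquad\zeta_q=\chi_{0,q}(q).
$$

Fix $q$. The integral in (\ref{twopartseq}) tends to zero as $r\to\infty$, by the Riemann-Lebesgue lemma. Hence the sum tends to zero along $\mathcal E$. Multiply the sum by $X^{-r}$, where $|X|=1$, and average over intervals in $\mathcal E$ whose lengths tend to infinity. By dominated convergence we get $\sum_{X_i=X}c_i=0$. So the sum vanishes identically, and the integral is zero for every $r\in\mathcal E$.

Now put
$$
 A(y)=\int_\R e^{iyt}e(t)\,dt.
$$
This function is continuous and tends to zero at infinity. The case $\rho=1$ gives $A(r\log p)=0$ for $r\in\mathcal E$. Uniformly in $t$,
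$$
 |1+\zeta_q\,q^{-1/2-it}|^{-2}=1-q^{-1/2}\big(\zeta_q\,q^{-it}+\bar\zeta_q\,q^{it}\big)+O(q^{-1}).
$$
Therefore, whenever $\lambda_q\neq0$ and $r\in\mathcal E$,
\begin{equation}\label{finaleq}
 \zeta_q\,A(r\log p-\log q)+\bar\zeta_q\,A(r\log p+\log q)=O(q^{-1/2}),
\end{equation}
with an implied constant that depends only on $\int|e(t)|\,dt$.

Let $y\in\R$, and let $r\to\infty$ in $\mathcal E$. By Lemma \ref{primelemma} we can choose split primes $q=q(r)$ with $\lambda_q\neq0$ and $r\log p-\log q\to y$. Then (\ref{finaleq}) gives $A(y)=0$. Thus $A=0$, and $e(t)=0$ for almost all $t$. This contradicts Lemma \ref{choicelemma}.\qed

\section{Modular forms}\label{modsec}
\subsection{Siegel modular forms}
Let $\Phi(Z)=\sum a(S',\Phi)e^{2\pi i\,{\rm tr}(S'Z)}$ be a cuspidal eigenform of weight $k$ for $\SSp_4(\Z)$ which is not a Saito-Kurokawa lift. We normalize it so that its coefficients lie in a number field. Let $\phi$ be the corresponding function on $G(\A)$, and let $\pi_\Phi$ be the representation it generates. Here $(\nu_1,\nu_2)=(k-\frac32,\frac12)$, so the admissible weights are those with $w\geq k-1$. The finite places contribute $1$ to the root number of $\pi_\Phi\times\AI(\Lambda)$, and the archimedean place contributes $(-1)^{\max(2k-3,2w)+\max(1,2w)}$. This is $-1$ exactly when $0<w<k-1$.

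\begin{theorem}\label{siegelthm}
Let $K$ and $p$ be arbitrary. Suppose that $w\geq k-1$, or that $w=0$ and $a(S',\Phi)\neq0$ for some $S'$ of discriminant $-D$.
\begin{enumerate}
 \item Every sufficiently long interval of non-negative integers contains an $n$ such that $L(\frac12,\pi_\Phi\times\AI(\Lambda))\neq0$ for some $\Lambda$ of weight $w$ and conductor $p^n$.
 \item If $w\neq k-1$, then the proportion of non-zero central values, among the $\Lambda$ of weight $w$ and conductor dividing $p^n$, has positive lower limit as $n\to\infty$.
\end{enumerate}
\end{theorem}
{\bf Proof.} i) By \cite[Sect.\ 5.1]{PSS}, there is a globally generic, cuspidal representation with the same finite components and the same infinitesimal character as $\pi_\Phi$. For $w\geq k-1$ we apply Theorem \ref{globalthm} to it.

Let $w=0$. The form $S'$ is primitive, so it represents a prime $q\nmid2pD$. Replacing $S'$ by an equivalent form, we may assume that it is the matrix $S_0$ in the sequence
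$$
 S_r=\begin{bmatrix}p^{2r}(a+bv+v^2)/q&p^r(v+b/2)\\p^r(v+b/2)&q\end{bmatrix},\qquad r\geq0,
$$
for some $v\in\Z$ with $q\mid a+bv+v^2$. We use this $v$ to define $t_q$. By (\ref{tqeq}), and by the invariance of $\phi$ under the rational element $n(v)h(q^{-1})\delta h(p^r)$,
$$
 b_r:=\FF(t_qh(p^r)\phi)=e^{-2\pi\,{\rm tr}(S)}\,p^{-kr}a(S_r,\Phi).
$$
The $a(S_r,\Phi)$ are coefficients of a Jacobi cusp form of weight $k$ and index $q$. Decompose it into eigenforms of $T_p$. For an eigenform with eigenvalue $\tau_p$, the corresponding coefficients have a generating series proportional to
$$
 \frac{1-\big(\frac{-D}p\big)p^{k-2}X}{1-\tau_pX+p^{2k-3}X^2};
$$
see \cite[Theorem 4.5]{EZ}. By \cite{SZ}, $\tau_p$ is a Hecke eigenvalue of a cusp form of weight $2k-2$. By Deligne's bound, $(b_r)$ therefore satisfies a linear recurrence whose characteristic polynomial $P_1$ has all its roots of absolute value $p^{-3/2}$. Also $b_0\neq0$.

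On the other hand, $\pi_{\Phi,p}$ is tempered \cite{We}. So $h(p)$ is annihilated on $(\pi_{\Phi,p})_N$ by a polynomial $P_2$ whose roots have absolute value $p^{-2}$. Put $\phi'=P_2(h(p))\phi$. Since $P_1$ and $P_2$ are coprime, the sequence $\FF(t_qh(p^r)\phi')$ is a non-zero solution of the same recurrence. It cannot vanish at $\deg P_1$ consecutive integers. Lemma \ref{condlemma} applies to $\phi'_p$, and the assertion follows from (\ref{besseleq}) and (\ref{FMeq}).

ii) Fix one character $\Lambda_0$ of weight $w$ and $p$-power conductor, with $\Lambda_0=1$ if $w=0$. The others are the $\Lambda_0\Lambda'$, where $\Lambda'$ is a ring class character of $p$-power conductor. Let $E$ be a number field containing $K$, the coefficients of $\Phi$, and the values of $\Lambda_0$ on finite ideles. We claim that, for the characters $\Lambda_0\Lambda'$ found in i), the central value remains non-zero when $\Lambda'$ is replaced by a conjugate over $E$.

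For $w=0$, some period $\mathcal B_{\Lambda'}(h(p^r)\phi)$ is non-zero. Up to a constant, this period is the sum of the Fourier coefficients of $\Phi$ over the class group of discriminant $-Dp^{2r}$, weighted by $\Lambda'^{-1}$. So the claim follows from (\ref{FMeq}). For $w\geq k$, both $\frac12$ and $\frac32$ are critical points of $L(s,\Pi\times\AI(\Lambda))$, and the value at $\frac32$ is non-zero. By \cite[Theorem 7.21]{HR}, the ratio of the two completed values is algebraic and Galois equivariant, which gives the claim.

The Galois group of the ring class tower is the product of $\Z_p$ and a finite group. Hence there are $O(p^n)$ characters $\Lambda'$ of conductor dividing $p^n$, and one of conductor $p^{n'}$ has $\gg p^{n'}$ conjugates over $E$. By i) we can take $n'\leq n$ with $n-n'$ bounded.\qed

\subsection{Maa{\ss} forms}
\begin{theorem}\label{maassthm}
Let $\tau_1$ and $\tau_2$ be the representations of $\GL_2(\A)$ attached to two non-proportional Hecke-Maa{\ss} cusp forms for $\SL_2(\Z)$, and let $\Pi$ be ${\rm Sym}^3\tau_1$ or $\tau_1\boxplus\tau_2$. Let $K$, $p$ and $w\geq0$ be arbitrary. Then every sufficiently long interval of non-negative integers contains an $n$ such that $L(\frac12,\Pi\times\AI(\Lambda))\neq0$ for some $\Lambda$ of weight $w$ and conductor $p^n$.
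\end{theorem}
{\bf Proof.} A form of full level is neither dihedral nor tetrahedral, so ${\rm Sym}^3\tau_1$ is cuspidal \cite{KSh}. Its exterior square $L$-function is $\zeta(s)L(s,{\rm Sym}^4\tau_1)$, which has a pole at $s=1$. In both cases $\Pi$ is therefore the transfer of a globally generic, cuspidal representation $\pi$ of $\SO_5={\rm PGSp}_4$; see \cite{GRS2}. The transfer is compatible with the local correspondence \cite{JS}, so $\pi$ is unramified at all primes. The numbers $\nu_1,\nu_2$ are purely imaginary, and every $w$ is admissible. Now Theorem \ref{globalthm} applies with $c=1$.\qed

\begin{thebibliography}{GRS2}
\bibitem[AS]{AS} M. Asgari, F. Shahidi: \emph{Generic transfer from GSp(4) to GL(4)}. Compos. Math. 142 (2006).
\bibitem[BS]{BS} R. Berndt, R. Schmidt: \emph{Elements of the representation theory of the Jacobi group}. Progr. Math. 163, Birkh\"auser, 1998.
\bibitem[Be1]{Be1} J. Bernstein: \emph{All reductive $p$-adic groups are tame}. Funct. Anal. Appl. 8 (1974).
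\bibitem[Be2]{Be2} J. Bernstein: \emph{On the support of Plancherel measure}. J. Geom. Phys. 5 (1988).
\bibitem[CV]{CV} C. Cornut, V. Vatsal: \emph{Nontriviality of Rankin-Selberg $L$-functions and CM points}. In: $L$-functions and Galois representations, Cambridge Univ. Press, 2007.
\bibitem[EZ]{EZ} M. Eichler, D. Zagier: \emph{The theory of Jacobi forms}. Progr. Math. 55, Birkh\"auser, 1985.
\bibitem[Fu]{Fu} M. Furusawa: \emph{On $L$-functions for $GSp(4)\times GL(2)$ and their special values}. J. Reine Angew. Math. 438 (1993).
\bibitem[FM]{FM} M. Furusawa, K. Morimoto: \emph{On the Gross-Prasad conjecture with its refinement for $(SO(5),SO(2))$ and the generalized B\"ocherer conjecture}. Compos. Math. 160 (2024); arXiv:2205.09503.
\bibitem[GT]{GT} W. T. Gan, S. Takeda: \emph{Theta correspondences for GSp(4)}. Represent. Theory 15 (2011).
\bibitem[GRS1]{GRS1} D. Ginzburg, S. Rallis, D. Soudry: \emph{$L$-functions for symplectic groups}. Bull. Soc. Math. France 126 (1998).
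\bibitem[GRS2]{GRS2} D. Ginzburg, S. Rallis, D. Soudry: \emph{Generic automorphic forms on $SO(2n+1)$: functorial lift to $GL(2n)$, endoscopy, and base change}. Int. Math. Res. Not. (2001).
\bibitem[GW]{GW} R. Gomez, N. Wallach: \emph{Holomorphic continuation of Bessel integrals for general admissible induced representations: the case of compact stabilizer}. Selecta Math. 18 (2012).
\bibitem[HR]{HR} G. Harder, A. Raghuram: \emph{Eisenstein cohomology for $GL_N$ and the special values of Rankin-Selberg $L$-functions}. Ann. of Math. Stud. 203, 2020.
\bibitem[HY]{HY} M.-L. Hsieh, S. Yamana: \emph{Bessel periods and anticyclotomic $p$-adic spinor $L$-functions}. Trans. Amer. Math. Soc. 377 (2024).
\bibitem[JS]{JS} D. Jiang, D. Soudry: \emph{Generic representations and local Langlands reciprocity law for $p$-adic $SO_{2n+1}$}. In: Contributions to automorphic forms, geometry, and number theory, Johns Hopkins Univ. Press, 2004.
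\bibitem[JZ]{JZ} D. Jiang, L. Zhang: \emph{On the non-vanishing of the central value of certain $L$-functions: unitary groups}. J. Eur. Math. Soc. 22 (2020).
\bibitem[Ki]{Ki} H. Kim: \emph{A note on Fourier coefficients of cusp forms on $GL_n$}. Forum Math. 18 (2006).
\bibitem[KSh]{KSh} H. Kim, F. Shahidi: \emph{Functorial products for $GL_2\times GL_3$ and the symmetric cube for $GL_2$}. Ann. of Math. 155 (2002).
\bibitem[KS]{KS} W. Kohnen, N.-P. Skoruppa: \emph{A certain Dirichlet series attached to Siegel modular forms of degree two}. Invent. Math. 95 (1989).
\bibitem[KV]{KV} J. Kolk, V. S. Varadarajan: \emph{On the transverse symbol of vectorial distributions and some applications to harmonic analysis}. Indag. Math. 7 (1996).
\bibitem[MW]{MW} C. M{\oe}glin, J.-L. Waldspurger: \emph{Spectral decomposition and Eisenstein series}. Cambridge Univ. Press, 1995.
\bibitem[Mo]{Mo} Y. Motohashi: \emph{An explicit formula for the fourth power mean of the Riemann zeta-function}. Acta Math. 170 (1993).
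\bibitem[PPSS]{PPSS} B. Paul, A. Pitale, A. Saha, R. Schmidt: \emph{An explicit refined Gan-Gross-Prasad identity for Fourier-Jacobi periods of degree 2 Siegel cusp forms}. arXiv:2608.26007.
\bibitem[Pe]{Pe} R. Penney: \emph{Abstract Plancherel theorems and a Frobenius reciprocity theorem}. J. Funct. Anal. 18 (1975).
\bibitem[PSS]{PSS} A. Pitale, A. Saha, R. Schmidt: \emph{Transfer of Siegel cusp forms of degree 2}. Mem. Amer. Math. Soc. 232 (2014).
\bibitem[PS]{PS} A. Pitale, R. Schmidt: \emph{Integral representation for $L$-functions for $GSp_4\times GL_2$}. J. Number Theory 129 (2009).
\bibitem[RY]{RY} M. Radziwi{\l}{\l}, L. Yang: \emph{Non-vanishing of twists of $GL_4(\A_\Q)$ $L$-functions}. arXiv:2304.09171.
\bibitem[Ro]{Ro} D. Rohrlich: \emph{On $L$-functions of elliptic curves and anticyclotomic towers}. Invent. Math. 75 (1984).
\bibitem[RS]{RS} Z. Rudnick, P. Sarnak: \emph{Zeros of principal $L$-functions and random matrix theory}. Duke Math. J. 81 (1996).
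\bibitem[Sa]{Sa} A. Saha: \emph{Siegel cusp forms of degree 2 are determined by their fundamental Fourier coefficients}. Math. Ann. 355 (2013).
\bibitem[Sh]{Sh} F. Shahidi: \emph{On certain $L$-functions}. Amer. J. Math. 103 (1981).
\bibitem[SZ]{SZ} N.-P. Skoruppa, D. Zagier: \emph{Jacobi forms and a certain space of modular forms}. Invent. Math. 94 (1988).
\bibitem[Va]{Va} V. Vatsal: \emph{Uniform distribution of Heegner points}. Invent. Math. 148 (2002).
\bibitem[Wa]{Wa} J.-L. Waldspurger: \emph{Correspondances de Shimura et quaternions}. Forum Math. 3 (1991).
\bibitem[We]{We} R. Weissauer: \emph{Endoscopy for GSp(4) and the cohomology of Siegel modular threefolds}. Lecture Notes in Math. 1968, Springer, 2009.
\end{thebibliography}

\end{document}
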